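\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newenvironment{repthm}[1]{\def\rep@title{Theorem \ref{#1}}\begin{rep@theorem}}{\end{rep@theorem}}
\makeatother

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}
\newtheorem*{prob*}{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\HOM}{\mathbb{H}\mathrm{om}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}_2}
\newcommand{\OU}{\mathcal{O}_2^{\mathcal{U}}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ba}{\mathbf{a}}
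\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cb}{\mathrm{cb}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Ultraproduct embeddings and nuclearity]{On ultraproduct embeddings and nuclearity for $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $C^*$-algebraic counterpart of Jung's theorem: a separable unital $C^*$-algebra that embeds into the ultrapower $\OU$ of the Cuntz algebra is nuclear if and only if its embedding is unique up to unitary equivalence, if and only if its space of embeddings is separable. This is a converse to Kirchberg's uniqueness theorem. More generally, every embedding of a separable non-nuclear $C^*$-algebra into an ultraproduct of separable, simple, exact, infinite-dimensional $C^*$-algebras can be deformed, along arbitrarily short paths, into continuum many inequivalent embeddings. Hence embeddings of a non-nuclear algebra into such an ultraproduct are never classified by $K$-theory and traces. We also show that every separable exact non-nuclear $C^*$-algebra has a non-nuclear embedding into $\OU$, and that separable exact weakly semiprojective $C^*$-algebras are nuclear.
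\end{abstract}

\maketitle

Amenable operator algebras tend to sit inside large algebras in only one way. For tracial von Neumann algebras this behavior is known to characterize amenability. Jung proved in \cite{jung} that a finitely generated tracial von Neumann algebra with exactly one embedding into $R^\U$, up to unitary conjugation, is hyperfinite. Ozawa showed in the appendix of \cite{topdyn} that the space of embeddings of a non-hyperfinite embeddable II$_1$-factor is not even separable. Atkinson and Kunnawalkam Elayavalli \cite{AK} then characterized amenability of embeddable algebras by a stability property and by conjugacy under ucp maps, and they extended Ozawa's theorem to arbitrary ultraproducts of II$_1$-factors in response to a question of Popa \cite{popa}.

For $C^*$-algebras, amenability is nuclearity, and the role of $R$ is played by the Cuntz algebra $\OO$. Kirchberg's uniqueness theorem says that a separable unital nuclear $C^*$-algebra has exactly one unital embedding into the norm ultrapower $\OU$. Uniqueness theorems of this kind drive the classification of $C^*$-algebras \cite{KP,gabe,schaf,CGSTW}, and they assume that the domain or the maps are nuclear. The purpose of this article is to prove the converse. The hypothesis corresponding to Connes embeddability comes from Kirchberg's Embedding Problem (KEP).

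\begin{prob*}[KEP]
Given a separable unital $C^*$-algebra $A$, is there a unital embedding $A\to\OU$?
\end{prob*}

\noindent When there is one, we say that $A$ \emph{satisfies KEP}. All separable exact algebras do \cite{KP}, as do all MF algebras. A counterexample was recently given in \cite{openai}. Our first characterization is as follows.

\begin{repthm}{jungthm}
Let $A$ be a separable unital $C^*$-algebra satisfying KEP. Then $A$ is nuclear if and only if any two embeddings of $A$ into $\OU$ are unitarily equivalent, if and only if each embedding is a ucp-conjugate of every other, if and only if the space of unitary equivalence classes of embeddings is separable.
\end{repthm}

\noindent Jung's notion of tubularity was carried over to $C^*$-algebras by Goldbring and Sinclair \cite{GS}. However, the proofs in \cite{jung,AK} finish with a conditional expectation from the ultrapower onto the embedded algebra. Without that expectation they show only that the embedding is a nuclear map, and every exact algebra has such an embedding. So one has to construct a second embedding of an algebra about which nothing is known except that it is not nuclear. For $C^*_r(\mathbb F_2)$ the random matrices of \cite{HT} provide one, but a general exact algebra comes with no such models.

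Our construction modifies a given embedding, and it works far beyond $\OO$.

\begin{repthm}{rigid}
Let $A$ be a separable unital $C^*$-algebra, and let $\pi$ be an embedding of $A$ into an ultraproduct of separable, simple, exact, infinite-dimensional unital $C^*$-algebras. If $A$ is nuclear, then every embedding $\rho$ with $\|\rho-\pi\|<1$ is unitarily equivalent to $\pi$. If $A$ is not nuclear, then for every $\eps>0$ there are continuum many pairwise inequivalent embeddings $\rho$ with $\|\rho-\pi\|\le\eps$, all of which are homotopic to $\pi$ and agree with $\pi$ on traces.
\end{repthm}

\noindent The codomain may be the ultrapower of a Kirchberg algebra, of a UHF algebra, or of the Jiang--Su algebra. Thus there is no non-nuclear domain for which the nuclearity assumption can be dropped from the classification of such embeddings by $K$-theory and traces.

For exact algebras we also obtain counterparts of the stability theorem of \cite{AK}, and we answer the $C^*$-version of the question raised there about conjugacy by automorphisms.

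\begin{repthm}{exactthm}
A separable unital exact $C^*$-algebra is nuclear if and only if all of its embeddings into $\OU$ are conjugate by automorphisms of $\OU$, if and only if all of them are nuclear, if and only if all of them lift.
\end{repthm}

\begin{repthm}{wsp}
Every separable, exact, weakly semiprojective $C^*$-algebra is nuclear.
\end{repthm}

\noindent The closest earlier result known to us is the recent theorem of Awazu and of Roydor that exact $C^*$-algebras with the local lifting property are nuclear (see \cite[Theorem B]{roydorLLP} and the discussion following it). For an exact non-nuclear algebra, that theorem gives a ucp map into some quotient $C^*$-algebra with no local lift. The results above require the obstruction to be multiplicative and, at the same time, to take values in a prescribed ultraproduct. Nuclearity has also been characterized by similarity \cite{pisier} and by Ulam stability \cite{roydorUlam}, in both cases for maps into von Neumann algebras.

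The proof has three steps. First, non-nuclearity provides operators $v_i$ commuting with $A$ which can be used to perturb a free semicircular system by a small amount in the completely bounded norm. Undoing the perturbation with a unitary deforms $A$ inside an amplified free group factor. The perturbation is a semicircular, operator-valued relative of the analytic family of Pytlik and Szwarc \cite{PS}. Free group factors were linked to arbitrary non-injective algebras in a different way in \cite{BV,roydorUlam}, and \cite{roydorUlam} also uses an operator-valued form of the Pytlik--Szwarc family. Second, we cut the deformation down to finite rank by the method of Voiculescu's proof that quasidiagonality is a homotopy invariant \cite{voic}, and we replace the semicircular system with the matrices of Haagerup and Thorbj\o rnsen \cite{HT}. Third, we insert the resulting finite-dimensional perturbations into the given embedding by excision. As in the work of Junge and Pisier \cite{JP}, the outcomes are told apart by tensoring with matrices of rapidly growing size.

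The first two steps occupy \S\ref{reps} and the third occupies \S\ref{embs}. The characterizations are derived in \S\ref{conj} and \S\ref{stab}, and \S\ref{groups} contains consequences for groups and two questions.

\section{Preliminaries}

Unless we say otherwise, $C^*$-algebras, inclusions, and $*$-homomorphisms are unital. An \emph{embedding} is an injective $*$-homomorphism. The symbol $\otimes$ between $C^*$-algebras is the minimal tensor product, $(E)_{\le1}$ is the closed unit ball of $E$, and $\tr_N$ is the normalized trace on $\M_N$. A linear map is \emph{self-adjoint} if it commutes with the involution. Our general reference is \cite{BO}.

\subsection{Nuclearity}

For an operator $x$, let $\bar x$ be the corresponding operator on the conjugate Hilbert space. We use two results from \cite[\S2]{haagdec}. The first is Haagerup's Cauchy--Schwarz inequality
\begin{equation}\label{CS}
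\begin{split}
\Big\|\sum x_i\otimes y_i\Big\|&\le\Big\|\sum x_i\otimes\bar x_i\Big\|^{1/2}\Big\|\sum y_i\otimes\bar y_i\Big\|^{1/2}\\
&\le\Big\|\sum x_i\otimes\bar x_i\Big\|^{1/2}\Big\|\sum y_i^*y_i\Big\|^{1/4}\Big\|\sum y_iy_i^*\Big\|^{1/4}.
\end{split}
\end{equation}
The second is his form of Connes's criterion \cite{connes}: a non-injective finite von Neumann algebra has a nonzero central summand containing unitaries $u_1,\dots,u_m$ with $\|\sum u_j\otimes\bar u_j\|<m$.

The next lemma is the only place where non-nuclearity enters our construction. The reduction to a finite algebra in its proof follows \cite{haagdec}; see also \cite[Proposition 3.4]{roydorUlam}.

\begin{lem}\label{witness}
Let $A$ be separable and non-nuclear, and let $\gamma>0$. There are a representation $\sigma$ of $A$ on a separable Hilbert space $H$, a unit vector $\xi\in H$, and self-adjoint elements $a_1,\dots,a_n\in A$ and $v_1,\dots,v_n\in\sigma(A)'$ such that
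\[
\sum_i a_i^2\le1,\qquad \Big\|\sum_i v_i\otimes\bar v_i\Big\|\le\gamma^2,\qquad \sum_i\langle\sigma(a_i)v_i\xi,\xi\rangle>10.
\]
\end{lem}

\begin{proof}
The bidual $A^{**}$ is not injective \cite{CEinj}, and it is a product of von Neumann algebras generated by cyclic representations of $A$. So some representation $\sigma$ generates a non-injective von Neumann algebra $M$ with separable predual, which we may take to be semifinite or of type III. In the first case put $L=M$. In the second case write $M=L\rtimes\mathbb R$ with $L$ semifinite \cite{tak}. Then $L$ is not injective, since injectivity passes to crossed products by $\mathbb R$ \cite[\S6]{connes}. Averaging the dual action against an invariant mean gives a conditional expectation $M\to L$, which need not be normal.

In both cases $L$ is a product of amplifications of finite corners, so $pLp$ is non-injective for some finite projection $p\in L$. After shrinking $p$, there are unitaries $u_1,\dots,u_m\in pLp$ with $\|\sum u_j\otimes\bar u_j\|<m$. Replacing this list by the list of all its products of a large fixed length, we may assume that
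\[
\Big\|\sum_j u_j\otimes\bar u_j\Big\|\le\frac{\gamma^2m}{400}.
\]
A tracial state of $pLp$, composed with the expectation, is a state on $pMp$ invariant under each $\mathrm{Ad}\,u_j$. Normal states are weak$^*$ dense in the state space, so by the Hahn--Banach theorem there are normal states $\omega$ on $pMp$ with $\max_j\|\omega(u_j^*\,\cdot\,u_j)-\omega\|$ arbitrarily small.

Put $M$ in standard form \cite{haagstd} on $H$, with conjugation $J$, and let $\xi$ be the vector in the positive cone that represents $\omega(p\,\cdot\,p)$. Set $w_j=Ju_jJ\in M'$. The vector $u_jw_j\xi$ lies in the positive cone and represents $\omega(u_j^*\,\cdot\,u_j)$. By the Powers--St\o rmer inequality it is close to $\xi$, so we can arrange that $\re\sum_j\langle u_jw_j\xi,\xi\rangle>m/2$. Kaplansky's density theorem gives contractions $c_j\in A$ with
\[
\re\sum_j\langle\sigma(c_j)w_j\xi,\xi\rangle>m/2.
\]
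Now let $n=2m$ and
\begin{align*}
a_{2j-1}&=m^{-1/2}\re c_j,& a_{2j}&=m^{-1/2}\im c_j,\\
v_{2j-1}&=20m^{-1/2}\re w_j,& v_{2j}&=-20m^{-1/2}\im w_j.
\end{align*}
The three assertions follow from the identities $\sum a_i^2=\frac1{2m}\sum(c_j^*c_j+c_jc_j^*)$, $\sum v_i\otimes\bar v_i=\frac{400}m\re\sum w_j\otimes\bar w_j$, and $\sum\sigma(a_i)v_i=\frac{20}m\re\sum\sigma(c_j)w_j$.
\end{proof}

\subsection{Ultraproducts}

Fix a free ultrafilter $\U$ on $\mathbb N$. The \emph{ultraproduct} $\prod_{k\to\U}B_k$ of $C^*$-algebras $B_k$ is the algebra of bounded sequences modulo those with $\lim_{k\to\U}\|b_k\|=0$. We write $(b_k)_\U$ for the class of $(b_k)$; this makes sense as soon as $b_k$ is defined and bounded on a set in $\U$. Unitaries in an ultraproduct lift to sequences of unitaries. By a diagonal argument, approximately unitarily equivalent embeddings of a separable algebra into an ultraproduct are unitarily equivalent.

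The following notions are modeled on those of \cite{topdyn,AK}.

\begin{dfn}
Let $A$ be separable and let $B=\prod_{k\to\U}B_k$.
\begin{enumerate}
\item Given embeddings $\pi,\rho:A\to B$, we call $\rho$ a \emph{ucp-conjugate} of $\pi$ if $\rho=(\varphi_k)_\U\circ\pi$ for some ucp maps $\varphi_k:B_k\to B_k$.
\item $\HOM(A,B)$ is the set of unitary equivalence classes of embeddings $A\to B$, with the metric $\inf_u\sum_j2^{-j}\|\pi(x_j)-u\rho(x_j)u^*\|$. Here $u$ ranges over the unitaries of $B$, and $(x_j)$ is a fixed dense sequence in $(A)_{\le1}$.
\end{enumerate}
\end{dfn}

\begin{thm}[Kirchberg; see \cite{KP,gabe}]\label{kirch}
Every separable exact $C^*$-algebra embeds into $\OO$. Any two embeddings of a separable nuclear $C^*$-algebra into $\OU$ are unitarily equivalent.
\end{thm}

\noindent The second statement is a case of the uniqueness theorem for nuclear $\OO$-stable maps \cite[Theorem 3.23]{gabe}, because $\OU$ is simple and each of its separable subalgebras commutes with a copy of $\OO$.

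Given an embedding $\pi:A\to\prod_{k\to\U}B_k$, we use a Hamel basis to choose unital self-adjoint linear maps $\pi_k:A\to B_k$ with $\pi(a)=(\pi_k(a))_\U$. We call them \emph{coordinates} of $\pi$. They need not be bounded. Still, for each finite-dimensional subspace $G\subset A$ and each $d$ we have
\begin{equation}\label{coord}
\|(\id_{\M_d}\otimes\pi_k)(x)\|\to\|x\|\quad\text{and}\quad\|\pi_k(ab)-\pi_k(a)\pi_k(b)\|\to0
\end{equation}
along $\U$, uniformly for $x\in(\M_d\otimes G)_{\le1}$ and $a,b\in(G)_{\le1}$.

\begin{lem}\label{internal}
Let $(\pi_k)$ be coordinates of an embedding of $A$, let $\psi:A\to\M_d$ be ucp, and let $G\subset A$ be a finite-dimensional operator system. There are ucp maps $\psi_k:B_k\to\M_d$ with $\lim_{k\to\U}\|(\psi_k\circ\pi_k-\psi)|_G\|=0$.
\end{lem}

\begin{proof}
By \eqref{coord}, $\pi_k|_G$ is injective for $\U$-almost all $k$. The maps $\psi\circ(\pi_k|_G)^{-1}:\pi_k(G)\to\M_d$ are unital and self-adjoint. Their cb norms are attained at the $d$th matrix level by Smith's lemma, so they tend to $1$. A unital self-adjoint map from an operator system to $\M_d$ with cb norm $1+\eta$ is within $2\eta$ of a ucp map (see \cite[Appendix B]{BO} for both facts). Extend these ucp maps to $B_k$ by Arveson's theorem.
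\end{proof}

\subsection{Semicircular systems and their microstates}\label{semi}

Fix $n$. The full Fock space $\mathcal F$ over $\mathbb C^n$ has an orthonormal basis $(e_w)$ indexed by the words in $\{1,\dots,n\}$. Let $\Omega=e_\emptyset$, and let $P$ be the projection onto $\mathbb C\Omega$. Define $\ell_ie_w=e_{iw}$ and $r_ie_w=e_{wi}$, and set
\begin{align*}
s_i&=\ell_i+\ell_i^*,&\cS&=C^*(1,s_1,\dots,s_n),\qquad\cN=\cS'',\\
\tilde s_i&=r_i+r_i^*,&\cR&=C^*(1,\tilde s_1,\dots,\tilde s_n).
\end{align*}
We recall from \cite{VDN} that $\tau=\langle\,\cdot\,\Omega,\Omega\rangle$ is a faithful trace on $\cN$ and that $\cR'=\cN$. Also, there is a trace-preserving ucp map $\Phi$ on $\cN$ which acts on $L^2(\cN)=\mathcal F$ by $e_w\mapsto2^{-|w|}e_w$. A vector supported on words of length $k$ equals $x\Omega$ for a polynomial $x$ in the $s_i$, and Bo\.zejko's inequality \cite{boz} says that $\|x\|\le(k+1)\|x\|_2$. Since $\sum_k(k+1)2^{-k}=4$, we get
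\begin{equation}\label{smooth}
\Phi(\cN)\subset\cS,\qquad\|\Phi(x)\|\le4\|x\|_2,\qquad\tau(\Phi(x)s_i)=\tfrac12\tau(xs_i)\qquad(x\in\cN).
\end{equation}

By the theorem of Haagerup and Thorbj\o rnsen \cite{HT}, together with Voiculescu's asymptotic freeness, there are self-adjoint matrices $X_1^{(N)},\dots,X_n^{(N)}\in\M_N$ such that
\[
\|q(X^{(N)})\|\to\|q(s)\|\quad\text{and}\quad\tr_N(q(X^{(N)}))\to\tau(q(s))\qquad(N\to\infty)
\]
for every noncommutative polynomial $q$. We fix such matrices, with $\|X_i^{(N)}\|\le3$. They define an embedding $\cS\to\prod_N\M_N/\bigoplus_N\M_N$. Choose coordinates $\kappa_N:\cS\to\M_N$ for it with $\kappa_N(s_i)=X_i^{(N)}$. These satisfy \eqref{coord} as $N\to\infty$, and $\tr_N\circ\kappa_N\to\tau$ pointwise.

For a tuple $\bb=(b_1,\dots,b_n)$ in any $C^*$-algebra, put
\[
\Lambda_N(\bb)=\Big\|\sum_ib_i\otimes\overline{X_i^{(N)}}\Big\|.
\]
These numbers will distinguish our embeddings. Maps are applied to tuples entry by entry.

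\begin{lem}\label{test}\hspace*{\fill}
\begin{enumerate}
\item $|\Lambda_N(\bb)-\Lambda_N(\bb')|\le3\sum_i\|b_i-b_i'\|$, and $\Lambda_N(\varphi(\bb))\le\Lambda_N(\bb)$ for every complete contraction $\varphi$.
\item If the $b_i$ are self-adjoint elements of an exact $C^*$-algebra $B$ and $\|\sum b_i^2\|\le2$, then $\Lambda_N(\bb)<3$ for all large $N$.
\item If $b_i\in\M_d\otimes\M_N$ and $Z\in\M_{d,1}\otimes\M_N$, then
\[
\Big|\sum_i\tr_N\big(Z^*b_iZX_i^{(N)}\big)\Big|\le\Lambda_N(\bb)\,\tr_N(Z^*Z).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear. For (2), the $s_i$ have real matrices in the basis $(e_w)$, so the conjugates of the $X_i^{(N)}$ also define an embedding of $\cS$ into $\prod\M_N/\bigoplus\M_N$. Exactness of $B$ gives
\[
\big(B\otimes\textstyle\prod\M_N\big)\big/\big(B\otimes\bigoplus\M_N\big)=B\otimes\big(\prod\M_N/\bigoplus\M_N\big).
\]
Hence $\limsup_N\Lambda_N(\bb)=\|\sum b_i\otimes s_i\|\le2\|\sum b_i\otimes\ell_i\|=2\|\sum b_i^2\|^{1/2}<3$. For (3), note that $\Lambda_N(\bb)$ is the norm of the operator $Z\mapsto\sum b_iZX_i^{(N)}$ for the Hilbert--Schmidt norm.
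\end{proof}

\section{Deformations of representations}\label{reps}

We begin by perturbing a semicircular system. The point of the next proposition is that its estimate does not involve $n$ or $\|\sum v_i^2\|$.

\begin{prop}\label{analytic}
Let $0<\gamma\le\frac12$, and let $v_1,\dots,v_n\in B(H)$ be self-adjoint with $\|\sum v_i\otimes\bar v_i\|\le\gamma^2$. For each $t\in[0,1]$ there is a $*$-homomorphism $\theta_t:\cR\to B(H\otimes\mathcal F)$ with
\[
\theta_t(\tilde s_i)=1\otimes\tilde s_i+t\,v_i\otimes P,
\]
and $\|\theta_t-\theta_{t'}\|_\cb\le8\gamma|t-t'|$.
\end{prop}

\begin{proof}
Let $f\in\cR$. Since $f$ commutes with $s_j=\ell_j+\ell_j^*$, we may define
\[
\partial_j(f)=[\ell_j^*,f]=[f,\ell_j].
\]
From $\ell_i^*\ell_j=\delta_{ij}$ we get $\ell_i^*\partial_j(f)=\ell_i^*f\ell_j-\delta_{ij}f=\partial_i(f)\ell_j$. So for a word $w=w_1\cdots w_k$ with $k\ge1$ the two expressions
\[
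\partial_w(f):=\ell_{w_1}^*\cdots\ell_{w_{k-1}}^*[\ell_{w_k}^*,f]=[f,\ell_{w_1}]\ell_{w_2}\cdots\ell_{w_k}
\]
agree. The column $(\ell_j^*)_j$ and the row $(\ell_j)_j$ are contractions, because $\sum\ell_j\ell_j^*\le1$. Thus the first expression and the second expression give, respectively,
\[
\Big\|\sum_{|w|=k}\partial_w(f)^*\partial_w(f)\Big\|\le4\|f\|^2,\qquad\Big\|\sum_{|w|=k}\partial_w(f)\partial_w(f)^*\Big\|\le4\|f\|^2.
\]
The same argument applies when $f$ is a matrix over $\cR$.

Put $v_w=v_{w_1}\cdots v_{w_k}$ and $\Theta_k(f)=\sum_{|w|=k}v_w\otimes\partial_w(f)$. We have $\sum_{|w|=k}v_w\otimes\bar v_w=(\sum_iv_i\otimes\bar v_i)^k$, so \eqref{CS} yields $\|\Theta_k\|_\cb\le2\gamma^k$. Therefore
\[
\theta_t(f):=1\otimes f+\sum_{k\ge1}t^k\Theta_k(f)
\]
defines an analytic family of unital completely bounded maps on the complex disc $|t|<2$. For $t,t'\in[0,1]$,
\[
\|\theta_t-\theta_{t'}\|_\cb\le2|t-t'|\sum_kk\gamma^k\le8\gamma|t-t'|.
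\]

To see that $\theta_t$ is multiplicative, let $V=\sum_jv_j\otimes\ell_j^*$. Then $\Theta_k(f)=V^{k-1}[V,1\otimes f]$, and so
\[
\theta_t(f)=(1-tV)^{-1}(1\otimes f)(1-tV)\qquad\text{when }|t|\,\|V\|<1.
\]
The analytic function $t\mapsto\theta_t(ff')-\theta_t(f)\theta_t(f')$ thus vanishes near $0$, and hence on the whole disc. Finally, $[\ell_j^*,\tilde s_i]=\delta_{ij}P$ and $\ell_j^*P=0$, which gives the formula for $\theta_t(\tilde s_i)$. For real $t$ these operators are self-adjoint, so $\theta_t$ is a $*$-homomorphism.
\end{proof}

\begin{lem}[Christensen]\label{chr}
If $\theta,\theta':C\to B(K)$ are $*$-homomorphisms with $\|\theta-\theta'\|_\cb\le\eta\le1$, then $\theta'=\mathrm{Ad}\,U\circ\theta$ for a unitary $U$ with $\|U-1\|\le\eta$.
\end{lem}

\begin{proof}
The distance from an operator $x$ to the commutant of a $C^*$-algebra is half the cb norm of $[x,\,\cdot\,]$ on that algebra (\cite{christensen}; see \cite[Proposition 2.1]{CSSW}). Apply this to $(\theta'\oplus\theta)(C)$ and $x=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. We obtain $T$ with $\theta'(\cdot)T=T\theta(\cdot)$ and $\|T-1\|\le\eta/2$. Take $U=T|T|^{-1}$.
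\end{proof}

For a Hilbert space $K$, let $K\otimes\cS$ be the usual right Hilbert $\cS$-module, and let $\mathcal L(K\otimes\cS)$ be its algebra of adjointable operators.

\begin{prop}\label{chain}
Let $A$ be separable and non-nuclear, and let $0<\eps\le1$. There are self-adjoint $a_1,\dots,a_n\in A$ with $\sum a_i^2\le1$ and a representation $\sigma_0$ of $A$ on a separable Hilbert space $K$ with the following property. For every $m$ there are $*$-homomorphisms $\beta_0,\dots,\beta_m:A\to\mathcal L(K\otimes\cS)$ and a vector $z\in K\otimes\cS$ such that
\begin{enumerate}
\item $\beta_0=\sigma_0\otimes1$ and $\|\beta_{j+1}-\beta_j\|\le\eps/m$ for $0\le j<m$;
\item $\tau(\langle z,z\rangle)=1$ and $\sum_i\tau\big(\langle z,\beta_m(a_i)z\rangle s_i\big)>5$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{witness} and then Proposition \ref{analytic}, with $\gamma=\eps/16$. Given $m$, Lemma \ref{chr} provides unitaries $W_0=1,W_1,\dots,W_m$ on $H\otimes\mathcal F$ with $\theta_{j/m}=\mathrm{Ad}\,W_j\circ\theta_0$ and $\|W_{j+1}-W_j\|\le8\gamma/m$. Set
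\[
\alpha_j(a)=W_j^*(\sigma(a)\otimes1)W_j.
\]
Since $\sigma(A)\otimes1$ commutes with $\theta_{j/m}(\cR)$, the range of $\alpha_j$ lies in $(1\otimes\cR)'=B(H)\bar\otimes\cN$. Also $\|\alpha_{j+1}-\alpha_j\|\le\eps/m$. The unit vector $\zeta=W_m^*(\xi\otimes\Omega)$ satisfies
\begin{align*}
\sum_i\langle\alpha_m(a_i)(1\otimes\tilde s_i)\zeta,\zeta\rangle&=\sum_i\big\langle(\sigma(a_i)\otimes1)\theta_1(\tilde s_i)(\xi\otimes\Omega),\xi\otimes\Omega\big\rangle\\
&=\sum_i\langle\sigma(a_i)v_i\xi,\xi\rangle>10.
\end{align*}
Identify $H$ with $\ell^2$, and let $\mathcal X$ be the space of columns $y=(y_l)$ over $\cN$ for which $y^*y=\sum y_l^*y_l$ is bounded. The vectors $y\Omega$ are dense in $H\otimes\mathcal F$, and $(1\otimes\tilde s_i)y\Omega=ys_i\Omega$. So there is $y^0\in\mathcal X$ with
\begin{equation}\label{ten}
\tau(y^{0*}y^0)=1,\qquad\sum_i\tau\big(y^{0*}\alpha_m(a_i)y^0s_i\big)>10.
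\end{equation}

We now use $\Phi$ to pass from $\cN$ to $\cS$. Let $\tilde\cE$ be the Hilbert $\cS$-module obtained from the algebraic tensor product $\mathcal X\odot\cS$ and the inner product
\[
\langle y\otimes b,y'\otimes b'\rangle=b^*\Phi(y^*y')b'.
\]
Left multiplication on $\mathcal X$ gives a $*$-homomorphism $\Pi:B(H)\bar\otimes\cN\to\mathcal L(\tilde\cE)$. Let $\cE$ be the module obtained in the same way from $\cN\odot\cS$. By \eqref{smooth},
\[
\|y\otimes1\|^2\le4\|y^*y\|_2\le4\|y\|\,\tau(y^*y)^{1/2}.
\]
This has two consequences. First, $\cE$ is separable, since $(\cN)_{\le1}$ is $\|\cdot\|_2$-separable. Second, $y\otimes b$ is the norm limit of the elements obtained by truncating the column $y$. Thus $\tilde\cE=H\otimes\cE$, and under this identification $\Pi(T\otimes1)=T\otimes1$ for $T\in B(H)$.

By Kasparov's stabilization theorem \cite{kasparov}, $\cE\oplus(\ell^2\otimes\cS)\cong\ell^2\otimes\cS$. Put $K=H\otimes\ell^2$ and $\sigma_0=\sigma\otimes1$. Tensoring the isomorphism with $1_H$ identifies $\tilde\cE\oplus(K\otimes\cS)$ with $K\otimes\cS$. Define
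\[
\beta_j=(\Pi\circ\alpha_j)\oplus(\sigma_0\otimes1),\qquad z=(y^0\otimes1)\oplus0.
\]
Then (1) holds. Since $\langle z,\beta_m(a)z\rangle=\Phi(y^{0*}\alpha_m(a)y^0)$, assertion (2) follows from \eqref{smooth} and \eqref{ten}.
\end{proof}

Next we make the deformation finite-dimensional. Below, $\M_d$ is identified with $\M_d\otimes1$ inside tensor products. It is important that $\psi$ is chosen before $N$.

\begin{prop}\label{patch}
Let $A$ be separable and non-nuclear, and let $0<\eps\le\frac12$. There is a tuple $\ba=(a_1,\dots,a_n)$ of self-adjoint elements of $A$ with $\sum a_i^2\le1$ and the following property. For every finite-dimensional operator system $E\subset A$ and every $\delta>0$ there is a ucp map $\psi:A\to\M_d$ such that, for all large $N$, there are self-adjoint linear maps $\Delta_t:A\to\M_d\otimes\M_N$, $t\in[0,1]$, satisfying the following for all $a,b\in(E)_{\le1}$ and $t,t'\in[0,1]$.
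\begin{enumerate}
\item $\Delta_0=0$, $\Delta_t(1)=0$, and $t\mapsto\Delta_t(x)$ is continuous for every $x\in A$;
\item $\|\Delta_t(a)-\Delta_{t'}(a)\|\le\eps|t-t'|$;
\item $\|\Delta_t(ab)-\psi(a)\Delta_t(b)-\Delta_t(a)\psi(b)-\Delta_t(a)\Delta_t(b)\|\le\delta$;
\item $\big(\psi(a^*a)-\psi(a)^*\psi(a)\big)\Delta_t(b)=0$;
\item $\Lambda_N\big((\psi+\Delta_1)(\ba)\big)>5$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\ba$ and $\sigma_0$ from Proposition \ref{chain}, applied with $\eps/2$. Given $E$ and $\delta$, fix $m>3\eps/\delta$ and the corresponding $\beta_j$ and $z$. After a small perturbation and normalization, $z$ lies in $K_0\otimes\cS$ for a finite-dimensional subspace $K_0\subset K$. Let $\beta^{(u)}$, $u\in[0,1]$, be the piecewise affine path of ucp maps with $\beta^{(j/m)}=\beta_j$. It is $\frac\eps2$-Lipschitz in norm.

Let $f_0,\dots,f_m\ge0$ be the functions on $[0,1]$ whose squares are piecewise affine with $f_j(i/m)=\delta_{ij}$. Then $\sum f_j^2=1$, and $f_j(u)=0$ unless $|u-j/m|<1/m$. For $t,u\in[0,1]$ consider the ucp map
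\[
\Gamma_{t,u}=\sum_{j=0}^mf_j(u)^2\beta^{(tj/m)}.
\]
It is within $\eps/2m$ of $\beta^{(tu)}$, and hence within $\eps/m$ of one of the $*$-homomorphisms $\beta_j$. Consequently
\begin{equation}\label{gammadefect}
\|\Gamma_{t,u}(ab)-\Gamma_{t,u}(a)\Gamma_{t,u}(b)\|\le3\eps/m<\delta\qquad(a,b\in(A)_{\le1}).
\end{equation}

We substitute an approximately central operator for the variable $u$. Let $C$ be the separable $C^*$-algebra generated by the ranges of the $\beta_j$. Increasing finite-rank projections on $K$, tensored with $1$, form an approximate unit for the ideal of compact operators in $\mathcal L(K\otimes\cS)$. Taking convex combinations as in \cite{arveson}, we get finite-rank positive contractions $h_\nu$ on $K$ such that $h_\nu\to1$ strongly and $\|[h_\nu\otimes1,c]\|\to0$ for all $c\in C$. Suppressing ``$\otimes1$'', define
\[
D_t^\nu(a)=\sum_{j=1}^mf_j(h_\nu)\big(\beta^{(tj/m)}(a)-\beta_0(a)\big)f_j(h_\nu).
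\]
These maps are self-adjoint, they vanish at $1$, and $D_0^\nu=0$. Since $\sum f_j(h_\nu)^2\le1$,
\begin{equation}\label{lip}
\|D_t^\nu-D_{t'}^\nu\|\le\tfrac\eps2|t-t'|.
\end{equation}

Modulo null sequences, $(h_\nu)$ commutes with $C$. So there is a $*$-homomorphism from $C([0,1],C)$ to the sequence algebra of $\mathcal L(K\otimes\cS)$ which sends the function $u\mapsto\Gamma_{t,u}(a)$ to the class of $(\beta_0(a)+D_t^\nu(a))_\nu$. By \eqref{gammadefect}, the multiplicative defect of $\beta_0+D_t^\nu$ at a pair $a,b\in(A)_{\le1}$ has limit superior at most $3\eps/m$. This defect is Lipschitz in $(t,a,b)$, with a constant independent of $\nu$. By compactness, for large $\nu$ the maps $D_t=D_t^\nu$ satisfy
\begin{equation}\label{Ddefect}
\sup_{t\in[0,1],\ a,b\in(E)_{\le1}}\|D_t(ab)-\beta_0(a)D_t(b)-D_t(a)\beta_0(b)-D_t(a)D_t(b)\|<\delta.
\end{equation}
Moreover $f_j(h_\nu)z\to\delta_{jm}z$ in norm, so for large $\nu$ we also have
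\begin{equation}\label{Dtest}
\sum_i\tau\big(\langle z,(\beta_0(a_i)+D_1(a_i))z\rangle s_i\big)>5.
\end{equation}

Fix such a $\nu$. Let $p$ be the projection onto the finite-dimensional space spanned by $K_0$ and $\sigma_0(E)h_\nu K$. Identify $pB(K)p$ with $\M_d$, and let $\psi=p\sigma_0(\cdot)p$. Since $f_j(0)=0$ for $j\ge1$, each $D_t(x)$ is supported on $h_\nu K\otimes\cS$ on both sides, and in particular lies in $\M_d\otimes\cS$. For $a,b\in E$ we have $\beta_0(a)D_t(b)=\psi(a)D_t(b)$ and $D_t(a)\beta_0(b)=D_t(a)\psi(b)$. Thus $\beta_0$ can be replaced by $\psi$ in \eqref{Ddefect} and \eqref{Dtest}, and (4) holds for $D_t$.

Finally put $\Delta_t=(\id_{\M_d}\otimes\kappa_N)\circ D_t$. Since $t\mapsto D_t$ is piecewise affine, (1) holds. Since $\id\otimes\kappa_N$ is an $\M_d$-bimodule map, (4) holds. The elements $D_t(ab)$, for $t\in[0,1]$ and $a,b\in E$, lie in a single finite-dimensional subspace of $\M_d\otimes\cS$. So \eqref{coord} for $(\kappa_N)$ turns \eqref{lip} and \eqref{Ddefect} into (2) and (3) when $N$ is large. For (5), view $z$ as an element of $\M_{d,1}\otimes\cS$ and let $Z=(\id\otimes\kappa_N)(z)$. Then $\tr_N(Z^*Z)\to1$, and
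\[
\sum_i\tr_N\big(Z^*(\psi(a_i)+\Delta_1(a_i))ZX_i^{(N)}\big)
\]
converges to the left side of \eqref{Dtest}. Lemma \ref{test}(3) finishes the proof.
\end{proof}

\section{Deformations of embeddings}\label{embs}

We need a place in the codomain to put the perturbations $\Delta_t$. It is provided by a matrix form of the excision theorem of Akemann, Anderson, and Pedersen.

\begin{lem}\label{excise}
Let $B$ be separable, simple, and infinite-dimensional. Let $\varphi:B\to\M_q$ be ucp, let $F\subset B$ be a finite-dimensional operator system, and let $\eta>0$. There are a row $Y\in\M_{1,q}(B)$ with $\|Y\|\le1$ and positive contractions $e,g\in B$ with $\|e\|=1$ and $ge=e$ such that
\[
\|Y^*bY-\varphi(b)\otimes g^2\|\le\eta\|b\|\qquad(b\in F).
\]
\end{lem}

\begin{proof}
Represent $B$ irreducibly on a Hilbert space $K$. The representation is faithful, and it contains no nonzero compact operator because $B$ is simple, unital, and infinite-dimensional. By the matrix version of Glimm's lemma \cite[\S1.7]{BO}, there is an isometry $T:\mathbb C^q\to K$ such that $T^*(\cdot)T$ is as close to $\varphi$ on $F$ as we wish. Let $\xi_1,\dots,\xi_q$ be the columns of $T$. By Kadison's transitivity theorem there are $y_i\in B$ with $y_i\xi_1=\xi_i$. The state $\omega=\langle\,\cdot\,\xi_1,\xi_1\rangle$ is pure, and $[\omega(y_i^*by_j)]_{ij}=T^*bT$.

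By \cite{AAP} there is a net of positive norm-one elements $c\in B$ along which $\|c(x-\omega(x))c\|\to0$ for all $x\in B$. Put $g=\min(2c,1)$ and $e=(2c-1)_+$. Then $ge=e$, $\|e\|=1$, and $\|g(x-\omega(x))g\|\le4\|c(x-\omega(x))c\|$. For $Y=(y_1g,\dots,y_qg)$ it follows that $\|Y^*bY-T^*bT\otimes g^2\|\to0$. So we can obtain the required estimate with $\eta/2$ in place of $\eta$. Taking $b=1$ gives $\|Y\|^2\le1+\eta/2$, and we replace $Y$ by $(1+\eta/2)^{-1/2}Y$.
\end{proof}

\begin{prop}\label{surgery}
Let $A$, $\eps$, and $\ba$ be as in Proposition \ref{patch}. Let $(\pi_k)$ be coordinates of an embedding $A\to\prod_{k\to\U}B_k$, where each $B_k$ is separable, simple, and infinite-dimensional. For every finite-dimensional operator system $E\subset A$ and every $\delta>0$ there is a set $I\in\U$ with the following property. For each $k\in I$ and all large $N$ there are unital self-adjoint linear maps $\rho_t:A\to B_k$, $t\in[0,1]$, with $\rho_0=\pi_k$, such that for $a,b\in(E)_{\le1}$ and $t,t'\in[0,1]$,
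\begin{enumerate}
\item $\|\rho_t(a)-\rho_{t'}(a)\|\le\eps|t-t'|$;
\item $\|\rho_t(ab)-\rho_t(a)\rho_t(b)\|\le\delta$;
\item $\|\sum_i\rho_t(a_i)^2\|\le2$;
\item $\Lambda_N(\rho_1(\ba))>4$.
\end{enumerate}
\end{prop}

\begin{proof}
Enlarge $E$ so that it contains $a_1,\dots,a_n$ and $\sum a_i^2$, and let $G=\mathrm{span}(E\cdot E)$. Choose $\eta>0$ with
\[
4\eta+6\sqrt\eta\le\min\{\delta,1/4n\}.
\]
Let $\psi:A\to\M_d$ be given by Proposition \ref{patch} for $E$ and $\eta$, and let $\psi_k$ be given by Lemma \ref{internal} for $\psi$ and $G$. Let $I\in\U$ be the set of those $k$ for which
\[
\|\pi_k|_G\|\le1+\eta,\qquad\|(\psi_k\circ\pi_k-\psi)|_G\|\le\eta,\qquad\|\pi_k(ab)-\pi_k(a)\pi_k(b)\|\le\eta
\]
for all $a,b\in(E)_{\le1}$.

Fix $k\in I$ and any $N$ for which the maps $\Delta_t$ exist. Apply Lemma \ref{excise} to $\psi_k\otimes1_N:B_k\to\M_{dN}$, the operator system $\pi_k(G)$, and $\eta/2$. We get $Y,e,g$ with
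\begin{equation}\label{compress}
\|Y^*\pi_k(x)Y-\psi(x)\otimes g^2\|\le2\eta\qquad(x\in(G)_{\le1}).
\end{equation}
In particular $\|Y^*Y-1\otimes g^2\|\le2\eta$.

The function $u\mapsto\Delta_{tu}(a)$ belongs to $\M_{dN}\otimes C_0(0,1]$. Let $R_t(a)\in\M_{dN}\otimes B_k$ be its image under the functional calculus of $e$. Then $1\otimes g$ acts as a unit on $R_t(a)$. Conditions (2)--(4) of Proposition \ref{patch} hold for $R_t$, with $\eta$ in place of $\delta$, since they hold for each value of $u$. In particular $\|R_t(a)\|\le\eps\le\frac12$ for $a\in(E)_{\le1}$. Define
\[
\rho_t(a)=\pi_k(a)+YR_t(a)Y^*.
\]
These maps are unital and self-adjoint, $\rho_0=\pi_k$, and (1) holds.

Let $a,b\in(E)_{\le1}$ and put $C=\pi_k(a)Y-Y\psi(a)$. Expand $C^*C$, replace $\pi_k(a)^*\pi_k(a)$ by $\pi_k(a^*a)$, and apply \eqref{compress} to each of the four terms. This gives
\[
\big\|C^*C-\big(\psi(a^*a)-\psi(a)^*\psi(a)\big)\otimes g^2\big\|\le9\eta.
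\]
By Proposition \ref{patch}(4), $\|CR_t(b)\|\le3\sqrt\eta$. Using this estimate, its adjoint, and the estimate for $Y^*Y$, we find
\begin{align*}
\|\pi_k(a)YR_t(b)Y^*-Y\psi(a)R_t(b)Y^*\|&\le3\sqrt\eta,\\
\|YR_t(a)Y^*\pi_k(b)-YR_t(a)\psi(b)Y^*\|&\le3\sqrt\eta,\\
\|YR_t(a)Y^*YR_t(b)Y^*-YR_t(a)R_t(b)Y^*\|&\le2\eta.
\end{align*}
Together with Proposition \ref{patch}(3) and the choice of $I$, these show that
\[
\|\rho_t(ab)-\rho_t(a)\rho_t(b)\|\le4\eta+6\sqrt\eta.
\]
This proves (2). It also proves (3), since
\[
\Big\|\sum_i\rho_t(a_i)^2\Big\|\le\Big\|\rho_t\Big(\sum_ia_i^2\Big)\Big\|+\tfrac14\le(1+\eta)+\tfrac12+\tfrac14\le2.
\]

By \eqref{compress}, the element $Y^*\rho_1(a_i)Y=Y^*\pi_k(a_i)Y+Y^*YR_1(a_i)Y^*Y$ is within $6\eta$ of
\[
b_i:=\psi(a_i)\otimes g^2+R_1(a_i).
\]
The commutative algebra $C^*(1,e,g)$ has a character $\chi$ with $\chi(e)=1$, and then $\chi(g)=1$. Thus $(\id\otimes\chi)(b_i)=\psi(a_i)+\Delta_1(a_i)$. Lemma \ref{test}(1) and Proposition \ref{patch}(5) now give
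\[
\Lambda_N(\rho_1(\ba))\ge\Lambda_N(\bb)-18n\eta>5-18n\eta>4.\qedhere
\]
\end{proof}

We can now prove the theorem from which our characterizations will follow.

\begin{thm}\label{main}
Let $A$ be separable and non-nuclear. Let $\pi:A\to\prod_{k\to\U}B_k$ be an embedding, where each $B_k$ is separable, simple, exact, and infinite-dimensional, and let $\eps>0$. There are $a_1,\dots,a_n\in(A)_{\le1}$ and embeddings $\pi^\lambda:A\to\prod_{k\to\U}B_k$, $\lambda\in[0,1]$, with $\pi^0=\pi$, such that the following hold.
\begin{enumerate}
\item Each $\pi^\lambda$ is joined to $\pi$ by a path of embeddings $(\pi^\lambda_t)_{t\in[0,1]}$ that satisfies $\|\pi_t^\lambda-\pi_{t'}^\lambda\|\le\eps|t-t'|$.
\item If $\mu<\lambda$, then for all $C^*$-algebras $C_k\supset B_k$ and all ucp maps $\varphi_k:B_k\to C_k$,
\[
\sum_i\big\|(\varphi_k)_\U\big(\pi^\mu(a_i)\big)-\pi^\lambda(a_i)\big\|\ge\tfrac13.
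\]
\item If $A$ is exact and $\lambda>0$, then for all complete contractions $\varphi_k$ from $\mathrm{span}\{a_1,\dots,a_n\}$ to $B_k$,
\[
\sum_i\big\|(\varphi_k(a_i))_\U-\pi^\lambda(a_i)\big\|\ge\tfrac13.
\]
\end{enumerate}
\end{thm}

\begin{proof}
We may assume $\eps\le\frac12$. Take $\ba$ from Proposition \ref{patch}, and choose coordinates $(\pi_k)$ of $\pi$. Let $E_1\subset E_2\subset\cdots$ be finite-dimensional operator systems containing the $a_i$ whose union $A_0$ is a dense $*$-subalgebra of $A$. Let $I_l\in\U$ be given by Proposition \ref{surgery} for $E_l$ and $\delta=1/l$. Shrinking these sets, we may assume that they decrease and that $\min I_l\ge l$. For $k\in I_1$ let $l(k)$ be the largest $l$ with $k\in I_l$. Then $l(k)\to\infty$ along $\U$.

Fix $k\in I_1$ and put $\rho_t^{k,0}=\pi_k$. For $j=1,2,\dots$ we choose an integer $N(k,j)\ge k$ and maps $\rho_t^{k,j}$ as in Proposition \ref{surgery}, for $E_{l(k)}$, $\delta=1/l(k)$, and $N=N(k,j)$, in such a way that
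\begin{equation}\label{separate}
\Lambda_{N(k,j)}\big(\rho_1^{k,j}(\ba)\big)>4,\qquad\Lambda_{N(k,j)}\big(\rho_1^{k,j'}(\ba)\big)<3\quad\text{for }0\le j'<j.
\end{equation}
This can be done recursively. Indeed, $B_k$ is exact, so Proposition \ref{surgery}(3) and Lemma \ref{test}(2) show that the finitely many conditions on the right hold for all large $N$.

For $\lambda\in[0,1]$ put $j_\lambda(k)=\lceil\lambda k\rceil$ and
\[
\pi_t^\lambda(a)=\big(\rho_t^{k,j_\lambda(k)}(a)\big)_\U\qquad(a\in A_0).
\]
If $a\in E_l$, the sequence on the right is bounded on $I_l$. By Proposition \ref{surgery}, $\pi_t^\lambda$ is a $*$-homomorphism on $A_0$, with $\pi_0^\lambda=\pi$ and $\|\pi_t^\lambda(a)-\pi_{t'}^\lambda(a)\|\le\eps|t-t'|\,\|a\|$. So it extends to $A$, and the extension is injective because $\eps<1$. Setting $\pi^\lambda=\pi_1^\lambda$ gives (1).

If $\mu<\lambda$, then $j_\mu(k)<j_\lambda(k)$ for all large $k$. By \eqref{separate} and Lemma \ref{test}(1), applied with $N=N(k,j_\lambda(k))$,
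\[
3\sum_i\big\|\varphi_k\big(\rho_1^{k,j_\mu(k)}(a_i)\big)-\rho_1^{k,j_\lambda(k)}(a_i)\big\|\ge4-3.
\]
This proves (2). If $A$ is exact, then $\Lambda_N(\ba)<3$ for all large $N$ by Lemma \ref{test}(2). Since $N(k,j_\lambda(k))\ge k$, the same comparison proves (3).
\end{proof}

\section{Conjugation and the cardinality question}\label{conj}

We start with the $C^*$-version of Popa's question on the size of the space of embeddings. The codomains here need not be exact or simple.

\begin{cor}\label{card}
Let $A$ be a separable non-nuclear $C^*$-algebra satisfying KEP, and for each $k$ let $C_k$ be a $C^*$-algebra containing $\OO$. Then $\HOM(A,\prod_{k\to\U}C_k)$ has a uniformly separated subset of cardinality $2^{\aleph_0}$. In particular, it is not separable.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $B_k=\OO$. A unitary $u\in\prod_{k\to\U}C_k$ lifts to unitaries $u_k\in C_k$, so part (2) gives $\sum_i\|u\pi^\mu(a_i)u^*-\pi^\lambda(a_i)\|\ge\frac13$ for $\mu<\lambda$. Let $(x_j)$ be the sequence defining the metric, and choose $J$ so that each $a_i$ is within $1/12n$ of one of $x_1,\dots,x_J$. The classes $[\pi^\lambda]$ are then at mutual distance at least $2^{-J}/6n$.
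\end{proof}

\begin{thm}\label{jungthm}
Let $A$ be a separable $C^*$-algebra satisfying KEP. The following are equivalent.
\begin{enumerate}
\item $A$ is nuclear;
\item any two embeddings $A\to\OU$ are unitarily equivalent;
\item for any two embeddings $\pi,\rho:A\to\OU$, $\rho$ is a ucp-conjugate of $\pi$;
\item $\HOM(A,\OU)$ is separable.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem \ref{kirch} gives (1) $\Rightarrow$ (2), and (2) implies both (3) and (4). If $A$ is not nuclear, then (3) fails by Theorem \ref{main}(2), and (4) fails by Corollary \ref{card}.
\end{proof}

For other codomains, $K$-theory and traces distinguish embeddings even when the domain is nuclear. The appropriate form of Jung's theorem is then a local one.

\begin{thm}\label{rigid}
Let $A$ be separable, and let $\pi:A\to B=\prod_{k\to\U}B_k$ be an embedding, where each $B_k$ is separable, simple, exact, and infinite-dimensional.
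\begin{enumerate}
\item If $A$ is nuclear, then every embedding $\rho:A\to B$ with $\|\rho-\pi\|<1$ is unitarily equivalent to $\pi$.
\item If $A$ is not nuclear, then for every $\eps>0$ there are $2^{\aleph_0}$ pairwise unitarily inequivalent embeddings $\rho:A\to B$ such that $\|\rho-\pi\|\le\eps$, $\rho$ is homotopic to $\pi$, and $\omega\circ\rho=\omega\circ\pi$ for every tracial state $\omega$ on $B$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is a known averaging argument; compare \cite[\S3]{CSSWW}. By \cite{haagam}, $A$ has an approximate diagonal consisting of convex combinations $\sum c_j\,x_j^*\otimes x_j$ with $x_j\in(A)_{\le1}$. Put $y=\sum c_j\rho(x_j^*)\pi(x_j)$. Along the approximate diagonal, $\|\rho(a)y-y\pi(a)\|\to0$ for all $a\in A$, and $\limsup\|y-1\|\le\|\rho-\pi\|<1$. So the unitaries $y|y|^{-1}$ implement an approximate unitary equivalence, which in $B$ is a unitary equivalence.

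For (2), assume $\eps<1$ and take the embeddings of Theorem \ref{main}. Only the statement about traces remains. Let $\omega$ be a tracial state on $B$, and work in the finite von Neumann algebra generated by its GNS representation. Let $y$ be the element of least $\|\cdot\|_2$-norm in the weakly closed convex hull of $\{\rho(u)\pi(u)^*:u\in A\text{ unitary}\}$. By uniqueness, $\rho(u)y\pi(u)^*=y$ for all $u$. Since $\|y-1\|\le\eps$, the element $y$ is invertible. Hence $\rho(a)=y\pi(a)y^{-1}$ in this representation, and $\omega\circ\rho=\omega\circ\pi$.
\end{proof}

\begin{rmk}
The embeddings in (2) have the same $KK$-class as $\pi$, and they induce the same maps on $K$-theory with any coefficients. They are also full whenever $\pi$ is. Indeed, fullness says that $\pi$ remains isometric in every nonzero quotient of $B$, and then so does any $*$-homomorphism at distance less than $1$ from $\pi$.
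\end{rmk}

\section{Stability and nuclearity}\label{stab}

\begin{thm}\label{exactthm}
Let $A$ be a separable exact $C^*$-algebra. The following are equivalent.
\begin{enumerate}
\item $A$ is nuclear;
\item any two embeddings $A\to\OU$ are conjugate by an automorphism of $\OU$;
\item every embedding $A\to\OU$ is a nuclear map;
\item every embedding $A\to\OU$ lifts to a sequence of $*$-homomorphisms $A\to\OO$;
\item the restriction of every embedding $A\to\OU$ to every finite-dimensional operator system $E\subset A$ lifts to a sequence of ucp maps $E\to\OO$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{kirch} there is a constant-sequence embedding $\iota:A\to\OO\subset\OU$. If $A$ is nuclear, then every embedding is unitarily equivalent to $\iota$, which gives (2) and (4). The map $\iota$ is nuclear, and so is its composition with any automorphism; thus (2) $\Rightarrow$ (3). The Choi--Effros lifting theorem \cite{CElift} gives (3) $\Rightarrow$ (5), and (4) $\Rightarrow$ (5) is immediate. Finally, (5) $\Rightarrow$ (1) follows from Theorem \ref{main}(3), applied to $\pi=\iota$.
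\end{proof}

\noindent The local lifting property implies (5), so the theorem contains the separable unital case of the result of Awazu and Roydor quoted in the introduction.

Taking the algebra itself as the codomain gives the counterpart of the self-ucp stability theorem of \cite{AK}.

\begin{cor}\label{self}
A separable, simple, exact $C^*$-algebra $A$ is nuclear if and only if every embedding $A\to A^\U$ lifts to a sequence of ucp maps $A\to A$. In particular, if any two embeddings $A\to A^\U$ are unitarily equivalent, then $A$ is nuclear.
\end{cor}

\begin{proof}
One direction is the Choi--Effros theorem. If $A$ is not nuclear, then it is infinite-dimensional, and Theorem \ref{main}(3) applies to the constant-sequence embedding with $B_k=A$. For the last statement, note that unitary conjugates of the constant-sequence embedding lift.
\end{proof}

In the rest of this section, algebras and maps need not be unital. A separable $C^*$-algebra $A$ is \emph{weakly semiprojective} if, for every sequence of $C^*$-algebras $C_l$, every $*$-homomorphism $A\to\prod_lC_l/\bigoplus_lC_l$ lifts to a $*$-homomorphism $A\to\prod_lC_l$. This is the operator norm version of stability.

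\begin{thm}\label{wsp}
Every separable, exact, weakly semiprojective $C^*$-algebra is nuclear. It suffices to assume the lifting property above for $C_l=\OO$.
\end{thm}

\begin{proof}
Suppose that $A$ is exact and not nuclear. Then so is the algebra $A^+$ obtained by adjoining a unit. Fix a unital embedding $\iota:A^+\to\OO$, and apply Proposition \ref{surgery} to $A^+$ with $\eps=\frac12$ and $\pi_k=\iota$ for all $k$. With $E_l\subset A^+$ as in the proof of Theorem \ref{main} and $\delta=1/l$, we get integers $N_l\ge l$ and maps $\rho^{(l)}=\rho_1:A^+\to\OO$ with $\Lambda_{N_l}(\rho^{(l)}(\ba))>4$. By parts (1) and (2) of that proposition, these maps define a bounded unital $*$-homomorphism from $\bigcup_lE_l$ to $\prod_l\OO/\bigoplus_l\OO$, and it extends to $A^+$.

If its restriction to $A$ had a lift, there would be unital $*$-homomorphisms $\varphi_l:A^+\to\OO$ with $\|\varphi_l(a_i)-\rho^{(l)}(a_i)\|\to0$ for each $i$. But Lemma \ref{test} gives $\Lambda_{N_l}(\varphi_l(\ba))\le\Lambda_{N_l}(\ba)<3$ for large $l$, a contradiction.
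\end{proof}

\section{Concluding remarks for the group setting}\label{groups}

Elek and Szab\'o \cite{ES} characterized amenability of a sofic group by the uniqueness of its sofic representations. Since $C^*_r(\Gamma)$ is nuclear exactly when $\Gamma$ is amenable \cite{lance}, Theorems \ref{jungthm} and \ref{exactthm} give a parallel statement in the operator norm.

\begin{cor}
A countable exact group $\Gamma$ is amenable if and only if any two embeddings of $C^*_r(\Gamma)$ into $\OU$ are unitarily equivalent, if and only if any two are conjugate by an automorphism of $\OU$.
\end{cor}

There is also a version for matrix approximations, in which $\Gamma$ need not be exact. Let $\mathcal Q$ be the universal UHF algebra.

\begin{cor}
Let $\Gamma$ be a countable non-amenable group, and let $\pi$ be a homomorphism from $\Gamma$ to the unitary group of $\mathcal Q^\U$ with $\|\pi(x)\|\ge\|x\|_{C^*_r(\Gamma)}$ for all $x\in\mathbb C\Gamma$. For every $\eps>0$ there are $2^{\aleph_0}$ pairwise non-conjugate homomorphisms $\rho$ into the same group with $\sup_{g\in\Gamma}\|\rho(g)-\pi(g)\|\le\eps$ and $\|\rho(x)\|=\|\pi(x)\|$ for all $x\in\mathbb C\Gamma$.
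\end{cor}

\begin{proof}
The algebra $A=C^*(\pi(\Gamma))$ has the non-nuclear quotient $C^*_r(\Gamma)$, so it is not nuclear. Apply Theorem \ref{rigid} to its inclusion into $\mathcal Q^\U$.
\end{proof}

\noindent For residually finite $\Gamma$, such a $\pi$ is given by the regular representations of a separating chain of finite quotients.

Exactness of the domain was assumed throughout \S\ref{stab}. It cannot be removed from the lifting statements, as the full group $C^*$-algebra $C^*(\mathbb F_2)$ shows. We do not know whether it can be removed from the conjugacy statements.

\begin{qn}
Let $A$ be a separable $C^*$-algebra satisfying KEP. If any two embeddings of $A$ into $\OU$ are conjugate by an automorphism, must $A$ be exact, and hence nuclear?
\end{qn}

\begin{qn}
Is there a separable non-nuclear $C^*$-algebra $A$ with only one embedding into $A^\U$ up to unitary equivalence?
\end{qn}

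\noindent By Corollaries \ref{self} and \ref{card}, such an algebra cannot be both simple and exact, and it cannot both contain $\OO$ and satisfy KEP.

\end{document}
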